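\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\USp}{USp}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\nn}{\mathsf{n}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
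\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{thmS}{Theorem 3.6}
\newtheorem*{thmP}{Theorem 3.4}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\title{Sato--Tate Distributions on Abelian Varieties over CM Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the Sato--Tate conjecture for every non-generic abelian surface over a CM field, except for those of type $\mathbf B[C_2]$ whose endomorphism field is not CM. We also prove it in every dimension for products of abelian varieties of $\GL_2$-type over a CM field, and in particular for any number of elliptic curves. The proof for products combines automorphy lifting with a converse theorem that needs only regular algebraic twists.
\end{abstract}

\section{Introduction}
Let $A$ be an abelian variety of dimension $g$ over a number field $F$. At a good prime $v$ of norm $q_v$, the trace of Frobenius divided by $\sqrt{q_v}$ is a number $a_v\in[-2g,2g]$. The Sato--Tate conjecture predicts that the $a_v$ are distributed like the traces of random elements of a compact group $ST_A\subseteq\USp(2g)$. In this paper a \emph{CM field} is a totally real field or a totally imaginary quadratic extension of one. For elliptic curves the conjecture is known over all such fields \cite{HSBT,ACC}.

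For $g=2$ there are $52$ possible groups, divided into types $\mathbf A,\dots,\mathbf F$ by their identity components \cite{FKRS}. Type $\mathbf A$ is the generic one. Johansson \cite{Jo} settled types $\mathbf D$ and $\mathbf F$ over all number fields, and many other cases over totally real fields. N.~Taylor \cite{Ta}, again over totally real fields, finished type $\mathbf E$ and treated $\mathbf B[C_2]$ when the endomorphism field is CM. Fit\'e and Guitart \cite{FG} obtained results in higher dimension over totally real fields. Since they rely on Rankin--Selberg theory, all these results allow at most two factors $\SU(2)$ in $ST_A$. Over imaginary CM fields, Mudigonda \cite{Mu} proves potential automorphy for surfaces with quaternionic multiplication.

We prove the following.

\begin{thmS}
Let $A$ be an abelian surface over a CM field $F$ with $\End(A_{\overline\Q})\neq\Z$. If $A$ has type $\mathbf B[C_2]$, assume that its endomorphism field is CM. Then the Sato--Tate conjecture holds for $A$.
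\end{thmS}

\begin{thmP}
Let $F$ be a CM field. Let $A/F$ be isogenous to a product of any number of abelian varieties of $\GL_2$-type and abelian surfaces of type $\mathbf E$. Then the Sato--Tate conjecture holds for $A$ over $F$, and over every solvable Galois extension of $F$.
\end{thmP}

Here $\GL_2$-type is meant as in Definition~\ref{gl2}; it includes all elliptic curves and all abelian varieties with real multiplication over $F$. Theorem 3.6 contains Theorems 3.4 and 3.6 of \cite{Ta} and extends both to imaginary CM base fields. Theorem 3.4 also removes the bound on the number of factors $\SU(2)$. Our concern is the imaginary case, and totally real fields are included because the proofs cover them at no cost. We do not prove the full conjecture for surfaces: type $\mathbf A$, type $\mathbf B[C_2]$ with a non-CM endomorphism field, and general base fields are not treated here.

For surfaces we follow the method of \cite{Ha,Jo,Ta}. From three factors on, we need tensor products to be automorphic. We obtain this from a converse theorem in the tradition of \cite{CPS}, whose twists come from discrete series on an odd orthogonal group. The idea of proving a converse theorem by averaging functional equations over a family is due to Venkatesh \cite{Ve}; see also \cite{BL}. We supply the functional equations by tensoring a chain of congruences with a second representation, as in \cite{AD}.

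Section 2 states the conjecture and the tools. Section 3 deduces the two theorems. Section 4 proves the result on tensor products, and Section 5 proves the converse theorem. Theorem 3.6 does not depend on the last two sections.

\section{Setup}
\subsection{The conjecture}
Fix a prime $\ell$ and an isomorphism $\iota:\overline\Q_\ell\to\C$. Frobenius elements are geometric. Let $V=H^1(A_{\overline\Q},\overline\Q_\ell)$, let $G_A$ be the Zariski closure of the image of $G_F$ in the symplectic similitude group of $V$, and let $G_A^1$ be the kernel of the similitude character on $G_A$. The group $G_A$ contains the scalars; see \cite[\S2]{FKRS}.

\begin{defn}
The Sato--Tate group $ST_A$ is a maximal compact subgroup of $G_A^1(\C)$. We write $s(v)$ for its conjugacy class determined by $q_v^{-1/2}\iota(\Frob_v)$.
\end{defn}

\begin{conj}\label{ST}
The classes $s(v)$, ordered by $q_v$, are equidistributed for the image of Haar measure on $ST_A$.
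\end{conj}

\subsection{Proof strategy}
For a pure representation $\rho$, let $L(s,\rho)$ be its partial $L$-function, with the Frobenius eigenvalues scaled to absolute value $1$. We call it \emph{invertible} if it is holomorphic and nonzero on $\Re s\ge1$. Finitely many primes, and the primes of absolute degree greater than one, do not affect this property. Every irreducible representation of $ST_A$ occurs in some $V^{\otimes e}$, so Serre's criterion takes the following form.

\begin{thm}[{\cite[Appendix to Ch.~I]{Se}}]\label{serre}
Conjecture~\ref{ST} holds if $L(s,\rho)$ is invertible for every irreducible constituent $\rho$ of every $V^{\otimes e}$, other than powers of the cyclotomic character.
\end{thm}

\begin{defn}
A \emph{system} $M$ over $F$ is a weakly compatible system of semisimple two-dimensional representations of $G_F$ over the completions of a number field $E\subset\C$, pure of weight one, with Hodge--Tate weights $\{0,1\}$ at every embedding. In particular its members are unramified or crystalline outside a fixed finite set of bad places. It is \emph{strongly irreducible} if its members are absolutely irreducible on every open subgroup. We also write $M$ for the member selected by $\iota$.
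\end{defn}

The determinant of a system is the inverse cyclotomic character times a character of finite order. A regular algebraic cuspidal representation $\Sigma$ of $\GL_n$ over a CM field has Galois representations $r(\Sigma)$, and we call these \emph{automorphic}.

\begin{thm}[{\cite[\S7.1]{ACC}}]\label{acc}
Let $M_1,\dots,M_r$ be strongly irreducible systems over a CM field $F$, and let $a_i\geq1$. There is a finite Galois CM extension of $F$ over which all the $\Sym^{a_i}M_i$ are automorphic.
\end{thm}

We also use the following standard facts.
\begin{itemize}
\item Cyclic base change and automorphic induction \cite{AC}, and strong multiplicity one for isobaric representations.
\item For unitary cuspidal $\pi,\pi'$, the function $L(s,\pi\times\pi')$ has its functional equation and polynomial growth in vertical strips. It has no zero on $\Re s=1$ \cite{Sh}. Its only poles are simple ones at the points $1+it$ with $\pi'\simeq\tilde\pi|\cdot|^{-it}$.
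\item Automorphy descends along a solvable Galois extension of CM fields, provided the representation is irreducible over the larger field \cite[Prop.~6.5.13]{ACC}.
\item Away from $\ell$, the local restriction of $r(\Sigma)$ matches the local parameter of $\Sigma$ up to semisimplification \cite{Va}. For $n$ even, $\Sigma_\infty$ is determined by its weight \cite[Lemme~4.9]{Cl}.
\end{itemize}

\begin{defn}
A pure representation of $G_K$ is \emph{virtually automorphic} if there is a finite $\Z$-linear combination of cuspidal representations over $K$, each tempered at almost all places, with the following property. At almost all places of absolute degree one, its Satake parameter in the group ring $\Z[\C^\times]$ is the multiset of normalized Frobenius eigenvalues.
\end{defn}

\begin{thm}\label{tensor}
Let $M_1,\dots,M_r$ be strongly irreducible systems over a CM field $F$, and let $d\ge1$. There is a finite Galois CM extension $F'/F$ with the following property. If $F\subseteq F''\subseteq F'$ and $F'/F''$ is solvable, then every tensor product of at most $d$ of the $M_i$, with repetitions allowed, is virtually automorphic over $F''$.
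\end{thm}

This is proved in Section 4.

\section{Sato--Tate over CM fields}
\subsection{Preliminaries}
\begin{defn}\label{gl2}
An abelian variety $A/F$ is of \emph{$\GL_2$-type} if $\End_F(A)\otimes\Q$ contains a field $E$ of degree $\dim A$ such that $\operatorname{Lie}A$ is free over $E\otimes_\Q F$.
\end{defn}
The freeness is automatic if $E$ or $F$ is totally real. A surface has type $\mathbf E$ if $\End(A_{\overline\Q})\otimes\R\simeq M_2(\R)$. The decomposition below for such surfaces is that of \cite{Ta,FG,Mu}.

\begin{lem}\label{dec}
If $A$ is of $\GL_2$-type or is a surface of type $\mathbf E$, then $V$ is a direct sum of representations of the form $w$ or $M\otimes w$. Here $M$ is a strongly irreducible system, and $w$ becomes a sum of algebraic Hecke characters over an extension of degree at most two.
\end{lem}
\begin{proof}
In the first case the embeddings of $E$ split $V$ into systems. Their projective images are infinite because their Hodge--Tate weights are distinct. So each is strongly irreducible, a sum of characters, or induced from a quadratic extension.

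In the second case $G_F$ acts on $\End(A_{\overline\Q})$ through a finite subgroup of $\PGL_2(\R)$, which is cyclic or dihedral. By Tate's theorem this action is conjugation by a finite image representation $w:G_F\to\GL_2(E)$, where $E$ is a number field with $\End(A_{\overline\Q})\otimes E\simeq M_2(E)$. Thus $w$ is reducible or induced. The representation $g\mapsto w(g)^{-1}g$ on $V$ commutes with $M_2(E)$. Hence it has the form $M^{\oplus2}$, and $V\simeq M\otimes w$. Frobenius acts on $M^{\oplus 2}$ as an element of $\End(A_{\overline\F_v})\otimes E$, which gives compatibility. The local conditions pass from $V\otimes w^\vee$ to its summand $M$, and $M$ is strongly irreducible by Faltings' theorem.
\end{proof}

Call strongly irreducible systems $M_1,\dots,M_r$ \emph{independent} if no two of their projective representations are isomorphic on an open subgroup. By Goursat's lemma, every open subgroup then has Zariski dense image in $\PGL_2^r$. Two systems that are not independent have isomorphic projective representations on all of $G_F$, since $\PGL_2$ has trivial center. They therefore differ by an algebraic Hecke character. Call $K/F$ a \emph{cyclic tower} if it is obtained by successive cyclic extensions.

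\begin{prop}\label{inv}
Let $M_1,\dots,M_r$ be independent systems over a CM field $F$, and let $T=\bigotimes_i\Sym^{a_i}M_i$ with $r\geq1$ and all $a_i\ge1$. For every cyclic tower $K/F$ and every unitary Hecke character $\chi$ of $K$, the function $L(s,T|_{G_K}\otimes\chi)$ is invertible.
\end{prop}
\begin{proof}
We use induction on $r$, for all $F$, $K$ and $a_i$ at once. Let $F'/F$ be a Galois CM extension. By Brauer's theorem and Mackey's formula, our function is a product of integral powers of functions of the same kind, in which $F$ is replaced by a field $F''$ with $F'/F''$ solvable. So we may assume that the conclusion of Theorem~\ref{acc} (if $r\le2$) or of Theorem~\ref{tensor} (if $r\ge3$) holds over $F$ itself.

If $r\le2$, each $\Sym^{a_i}M_i$ is cuspidal over $F$. It stays cuspidal along the tower, because a strongly irreducible representation has no nontrivial self-twist. This settles $r=1$.

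For $r\geq2$ write $T=T'\otimes T''$, where $T''$ is the last factor. We claim that $T'$ and $T''$ agree with cuspidal representations $\pi'$ and $\pi''$ over $K$ at almost all places of degree one. We have just seen this for $r=2$. For $r\ge3$, note that $\Sym^aM$ is an integral polynomial in $M$ and $\det M$. So $T'$ agrees over $K$ with a combination $\sum n_j\pi_j$ of distinct unitary cuspidal representations, tempered almost everywhere. The order of the pole of $L(s,T'\otimes T'^\vee)$ at $s=1$ is $\sum n_j^2$. By Clebsch--Gordan and induction it is $1$. As $T'$ has positive dimension, the combination is a single cuspidal representation. The same applies to $T''$.

Now $L(s,\pi'\times\pi''\chi)$ is invertible unless $\pi''$ is a twist of $\tilde\pi'$. In that case Chebotarev's theorem gives $T'\otimes T'^\vee\simeq T''\otimes T''^\vee$ on $G_K$, contrary to independence.
\end{proof}

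\subsection{Products}
\begin{thm}\label{products}
Let $F$ be a CM field. Let $A/F$ be isogenous to a product of any number of abelian varieties of $\GL_2$-type and abelian surfaces of type $\mathbf E$. Then Conjecture~\ref{ST} holds for $A$ over every solvable Galois extension $K_1$ of $F$, including $F$.
\end{thm}
\begin{proof}
Choose a maximal independent set $M_1,\dots,M_r$ among the systems given by Lemma~\ref{dec}. Let $K_2/K_1$ be a multiquadratic extension over which all the $w$ are sums of characters. Every irreducible $G_{K_1}$-constituent of $V^{\otimes e}$ has the form $\rho=T\otimes w'$. Here $T=\bigotimes\Sym^{a_i}M_i$ with $a_i\ge0$, and $w'$ is irreducible and becomes a sum of algebraic Hecke characters over $K_2$.

Since $K_2/K_1$ is abelian, Clifford theory gives $w'=\Ind_K^{K_1}\chi$ for an algebraic Hecke character $\chi$ of an intermediate field $K$. So $L(s,\rho)=L(s,T|_{G_K}\otimes\chi)$. If $T$ is nontrivial, Proposition~\ref{inv} applies. If $T$ is trivial, Hecke's theorem gives invertibility unless $\chi$ is a power of the cyclotomic character. In that case irreducibility forces $K=K_1$ and $\rho=\chi$. We conclude by Theorem~\ref{serre}.
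\end{proof}

\begin{cor}
Let $E_1,\dots,E_r$ be elliptic curves over a CM field, without complex multiplication and pairwise non-isogenous over $\overline\Q$. Then $(a_v(E_1),\dots,a_v(E_r))$ is equidistributed in $[-2,2]^r$ for the measure $\prod_i\frac1{2\pi}\sqrt{4-x_i^2}\,dx_i$.
\end{cor}

\subsection{Surfaces and the case $\mathbf B[C_2]$}
\begin{thm}\label{surfaces}
Let $A$ be an abelian surface over a CM field $F$ with $\End(A_{\overline\Q})\neq\Z$. If $A$ has type $\mathbf B[C_2]$, assume that its endomorphism field is CM. Then Conjecture~\ref{ST} holds for $A$.
\end{thm}
\begin{proof}
Types $\mathbf D$ and $\mathbf F$ are covered by \cite{Jo}. A surface of type $\mathbf B[C_1]$ or $\mathbf C$ is isogenous over $F$ to a product of elliptic curves or has real multiplication over $F$. So these types and type $\mathbf E$ follow from Theorem~\ref{products}, with $r\le2$.

In type $\mathbf B[C_2]$ the endomorphism field $L$ is quadratic over $F$. Let $\sigma$ be its nontrivial automorphism and $\eta$ its character. Then $V=\Ind_L^FM$, where $M$ and $M^\sigma$ are independent systems with inverse cyclotomic determinant. Up to Tate twist, the constituents to be considered are $\eta$ and
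\[
\Ind_L^F(\Sym^aM\otimes\Sym^bM^\sigma)\quad(a\ne b),\qquad \As(\Sym^aM)\otimes\eta^j\quad(a\ge1,\ j=0,1),
\]
where $\As$ is tensor induction. Hecke's theorem handles $\eta$, and Proposition~\ref{inv} over $L$ handles the induced representations.

For the rest, choose a Galois CM extension $F'/F$ containing $L$ over which $\Sym^aM$ is automorphic; the field in \cite{ACC} may be taken Galois over $\Q$. By Brauer's theorem it suffices to treat $\As(\Sym^aM)|_{G_{F''}}\otimes\chi$, with $F'/F''$ solvable and $\chi$ of finite order. If $L\subseteq F''$, use Proposition~\ref{inv}.

Otherwise $\Sym^aM$ is attached to a cuspidal $\pi$ over $LF''$. The twisted Asai functions $L(s,\As(\pi)\otimes\chi)$ and $L(s,\As(\pi)\otimes\chi\eta)$ are meromorphic and have no zero on $\Re s=1$ (\cite[Theorem~5.1]{Sh}; see also \cite[Theorem~4.3]{GS}). Their product is $L(s,\Sym^aM\otimes\Sym^aM^\sigma\otimes\chi)$ over $LF''$, which is invertible by Proposition~\ref{inv}. Hence both are invertible.
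\end{proof}

\section{Tensor products}
\subsection{The twisting family}
Let $k$ be totally real and let $G=\SO_{2m+1}$ be split. Consider the following data:
\begin{itemize}
\item a generic discrete series representation $D$ of $G(\R)$;
\item a finite set $S=S_\infty\sqcup S_0\sqcup\{\fq\}$ of places, where $S_\infty$ is the set of real places, $S_0$ contains the places dividing $2\operatorname{disc}(k)$, and $\fq$ has norm $q$ and residue characteristic greater than $2m+1$;
\item a generic supercuspidal representation $\sigma_v$ of $G(k_v)$ for each $v\in S_0$.
\end{itemize}
For $n\geq1$ let $\cT_n$ be the set of globally generic cuspidal representations $\tau$ of $G(\A_k)$ with the following local components. They are unramified outside $S$, equal to $D$ on $S_\infty$, and equal to $\sigma_v$ on $S_0$. At $\fq$ they are subquotients of principal series induced from characters $\chi_1,\dots,\chi_m$, all of conductor $\fq^{2n}$. Put $R=q^{2n}$.

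\begin{thm}\label{converse}
For each even $N\ge2$ there is a pair $(m,D)$, with $m>2N$ and with the $2m$ entries of the infinitesimal character of $D$ at mutual distance at least $2$, such that the following holds for all $k$, $S$ and $\sigma_v$.

Let $\Pi_v$, for $v\notin S$, be unramified tempered representations of $\GL_N(k_v)$. Suppose that for all $n$ and all $\tau\in\cT_n$ the function $L^S(s,\Pi\times\tau)$ is entire, has polynomial growth in vertical strips, and satisfies
\begin{equation}\label{FE}
L^S(s,\Pi\times\tau)=c_nR^{2mN(1/2-s)}\gamma(s)L^S(1-s,\tilde\Pi\times\tau).
\end{equation}
Here $|c_n|=1$, and $c_n$ is independent of $\tau$. The function $\gamma$ is independent of $n$ and $\tau$, and on $\Re s\le-1$ it is holomorphic with polynomial growth in vertical strips. Then there is an isobaric automorphic representation of $\GL_N(\A_k)$ with component $\Pi_v$ at every $v\notin S$.
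\end{thm}

We prove this in Section 5. It is essential that $(m,D)$ does not depend on $k$.

By \cite{CKPSS,JS}, each $\tau$ has a transfer to $\GL_{2m}$ compatible with local parameters at every place. Moreover, every irreducible symplectic $2m$-dimensional representation of the Weil group of $k_v$ is the parameter of a generic supercuspidal. As in \cite{KLS}, we choose the parameter of $\sigma_v$ as follows. By Zsigmondy's theorem there is a prime $l_v$ modulo which $q_v$ has order $2m$. We induce, from the unramified extension of degree $2m$, a tame character that has order $l_v$ on inertia and value $-1$ on a uniformizer of $k_v$. This parameter is symplectic, and it is absolutely irreducible modulo every prime other than $l_v$.

With this choice, the transfer of $\tau\in\cT_n$ is cuspidal, self-dual and regular algebraic. It is therefore tempered, and its $p$-adic Galois representations $r(\tau)$ are crystalline at the places above $p$ outside $S$ \cite[Theorem~2.1.1]{BLGGT}.

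\subsection{Automorphy lifting}
A residual representation in characteristic $p$ is \emph{decomposed generic} if there is a prime $l\ne p$, split completely in the base field, such that at each place above $l$ it is unramified and no ratio of two Frobenius eigenvalues equals $l$. The next statement is \cite[Theorem~6.1.1]{ACC} as strengthened in \cite{MT}. We have used that an irreducible subgroup of $\GL_b(\overline\F_p)$ is adequate when $p\ge2b+2$.

\begin{thm}\label{lift}
Let $F'$ be an imaginary CM field, let $b\ge3$, and let $p>b^2$ be unramified in $F'$. Let $\rho:G_{F'}\to\GL_b(\overline\Q_p)$ be unramified almost everywhere and crystalline above $p$, with Hodge--Tate weights in an interval of length less than $p/2-b$. Suppose that:
\begin{enumerate}
\item $\bar\rho$ is irreducible on $G_{F'(\zeta_p)}$;
\item $\bar\rho$ is decomposed generic, and $\bar\rho(\sigma)$ is scalar for some $\sigma\notin G_{F'(\zeta_p)}$;
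\item there is a regular algebraic cuspidal $\Sigma_0$, unramified above $p$, with $\overline{r(\Sigma_0)}\simeq\bar\rho$ and with weight corresponding to the Hodge--Tate weights of $\rho$.
\end{enumerate}
Then $\rho\simeq r(\Sigma)$ for some $\Sigma$ of the same weight, and $\Sigma$ is unramified wherever both $\rho$ and $\Sigma_0$ are.
\end{thm}

\begin{lem}\label{scalar}
For each $b$ there is $J(b)$ with the following property. Let $F'/\Q$ be Galois and unramified at $p$, and suppose that $p-1$ has a prime factor $l_0>J(b)$. Then every irreducible $\bar\rho:G_{F'}\to\GL_b(\overline\F_p)$ satisfies condition 2 of Theorem~\ref{lift}.
\end{lem}
\begin{proof}
Let $\kappa:G_{F'}\to\Z/l_0$ be a surjection factoring through the mod $p$ cyclotomic character. By Chebotarev's theorem it suffices to find $\sigma$ with $\kappa(\sigma)\neq0$ that is scalar in all the $G_\Q$-conjugates $\bar\rho_i$ of $\bar\rho$. Suppose there is none. Then $\kappa$ factors through the image of $G_{F'}$ in $\prod_i\PGL_b(\overline\F_p)$. Let $\Delta$ be the preimage of this image in $\prod_i\SL_b(\overline\F_p)$, and let $\Delta_i$ be its projections.

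An irreducible group has no nontrivial normal $p$-subgroup. So \cite[Theorem~0.2]{LP} gives normal subgroups $\Delta_i^1\supseteq\Delta_i^2$ of $\Delta_i$ such that $[\Delta_i:\Delta_i^1]\le J(b)$, the quotient $\Delta_i^1/\Delta_i^2$ is a product of nonabelian simple groups, and $\Delta_i^2$ is abelian of order prime to $p$. We may assume $J(b)\ge b$.

Put $\Delta^j=\Delta\cap\prod_i\Delta_i^j$. The order of $\Delta/\Delta^1$ is prime to $l_0$. The group $\Delta^1/\Delta^2$ has normal image in each $\Delta_i^1/\Delta_i^2$, so it has no abelian composition factor. Hence $\kappa(x)\ne0$ for some $x\in\Delta^2$. Now $\Delta$ acts on $\Delta^2$ by permuting at most $b$ characters in each factor, and so through a group of order prime to $l_0$. The product of the conjugates of $x$ under this group is central and has $\kappa\ne0$. By Schur's lemma it is scalar in each factor, a contradiction.
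\end{proof}

Now fix $F$, the $M_i$ and $d$ as in Theorem~\ref{tensor}. Fix also the finitely many pairs $(m,D)$ attached to the even numbers $N\le4^d$.

\begin{prop}\label{aut}
There are a CM field $F'\supseteq F$ that is Galois over $\Q$, odd primes $p_1,p_2$ that are unramified in $F'$ and good for all $M_i$, and a prime $u\neq p_1,p_2$, with the following property. Let $F\subseteq F''\subseteq F'$ with $F'/F''$ solvable, and let $k$ be the maximal totally real subfield of $F''$. Suppose that $S_0$ contains a place above $u$ and that $S$ contains none above $p_1p_2$. Then $M_i\otimes r(\tau)$ is automorphic over $F''$, for all $i$, each of our pairs $(m,D)$, and all $\tau\in\bigcup_n\cT_n$.
\end{prop}
\begin{proof}
\emph{Step 1: the primes.} The obstruction to taking the square root of a character of finite order is a Brauer class of order at most two. It vanishes after adjoining enough $2$-power roots of unity. So there is an imaginary CM field $F_0\supseteq F$, Galois over $\Q$, over which each $M_i$ has a finite order twist $M_i'$ with inverse cyclotomic determinant. Choose an imaginary quadratic field $K_0\not\subseteq F_0$ and a newform of weight two and trivial character with complex multiplication by $K_0$. Let $M_0'$ be its system.

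Choose distinct large primes $p_1,p_2$, good for all these systems and split completely in $F_0K_0$ and in the coefficient fields. Require them to be $1$ modulo a prime exceeding all the $J(4m)$. Let $\bar M_i$, for $i\geq 1$, be a reduction of $M_i'$ modulo $p_1$, and let $\bar M_0$ be a reduction of $M_0'$ modulo $p_2$, all regarded as representations of $G_{F_0}$.

For $p_1$ in a set of density one, the image of $\bar M_i$ contains $\SL_2(\F_{p_1})$ for $i\geq1$ \cite[Lemma~7.1.3]{ACC}; we take such a $p_1$. The image of $\bar M_0$ is the normalizer of a split Cartan subgroup, since the inertia groups above $p_2$ generate the Cartan subgroup. So each $\bar M_i$, $i\ge0$, is absolutely irreducible on the kernel of its determinant.

\emph{Step 2: the field.} For $i\geq1$ let $Y_i/F_0$ be the smooth geometrically connected curve classifying elliptic curves $E$ with symplectic isomorphisms $H^1(E,\F_{p_1})\simeq\bar M_i$ and $H^1(E,\F_{p_2})\simeq\bar M_0$. We claim that at each place above $p\in\{p_1,p_2\}$ it has a point over $\Q_p^{\rm nr}$ with integral $j$-invariant.

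A lattice in the dual of the relevant $p$-adic representation is the Tate module of a $p$-divisible group of height two and dimension one \cite{Br}. Over $\overline\F_p$ every such group comes from an elliptic curve. By the Serre--Tate theorem the same holds over the Witt vectors of $\overline\F_p$. An isogeny of suitable degree prime to $p$ makes the isomorphism on $p$-torsion symplectic. The other level structure is unramified and imposes no condition. Since $Y_i$ is smooth, this point can be approximated by points over $\Q_p^{\rm nr}$, which proves the claim.

Apply Moret-Bailly's theorem \cite[Prop.~2.1]{HSBT} to $\operatorname{Res}_{F_0/\Q}\prod_iY_i$, which has real points. It gives a totally real Galois field $F_1$, unramified at $p_1p_2$ and linearly disjoint from any prescribed field, and points $E_i\in Y_i(F')$ over $F'=F_0F_1$ with $j(E_i)$ integral above $p_1p_2$. We choose the prescribed field so that the images of the $\bar M_i$ are unchanged over $F'$. Above each of $p_1,p_2$, the torsion of $E_i$ for the other prime is unramified, so $E_i$ has good reduction there. Let $u$ be a prime split completely in $F'$ and in the fields cut out by the $\bar M_i$.

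\emph{Step 3: lifting.} Let $v\in S_0$ lie above $u$. As $u\equiv1\pmod{p_1p_2}$, we have $l_v\ne p_1,p_2$. A decomposition group above $v$ lies in $G_{F'(\zeta_{p_1p_2})}$. It acts trivially on $\bar M_i$ and absolutely irreducibly on $\overline{r(\tau)}$. So any stable subspace of $\bar M_i\otimes\overline{r(\tau)}$ has the form $W\otimes\overline{r(\tau)}$. By Step 1, these tensor products satisfy condition 1 of Theorem~\ref{lift} for all $i\ge0$. Lemma~\ref{scalar} gives condition 2. The Hodge--Tate weights of $M_i'\otimes r(\tau)$ are distinct and depend only on $D$, so the bound on them holds when $p_1,p_2$ are large.

By base change and quadratic induction, $M_0'\otimes r(\tau)$ is automorphic over $F'$, of level prime to $p_1p_2$. Theorem~\ref{lift} at $p_2$ shows that $H^1(E_i)\otimes r(\tau)$ is automorphic, of level prime to $p_1$. Theorem~\ref{lift} at $p_1$ then shows that $M_i'\otimes r(\tau)$ is automorphic. Twist back and descend to $F''$.
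\end{proof}

\subsection{Proof of Theorem~\ref{tensor}}
Take $F',F'',k$ as in Proposition~\ref{aut}. Call a cuspidal representation over $F''$ \emph{allowed} if it is unramified and tempered at almost all places, including all places above $p_1p_2$. Let $\pi$ be allowed of rank $b\le4^{d-1}$, let $M$ be one of the $M_i$, and let $Z_w=M_w\otimes\pi_w$ be the product of the normalized local parameters. We show that $Z$ agrees, at almost all places of degree one, with a $\Z$-linear combination of allowed representations of rank at most $4b$. The theorem follows by iteration, starting from the trivial character.

Let $\Pi$ be the family of local parameters induced from $Z$ to $k$. Its rank is $N=2b[F'':k]$. Put into $S_0$ the places above $2u\operatorname{disc}(F'')$, and those below a place where $M$ is bad or $\pi$ is ramified or not tempered. Choose $\fq$ outside $S_0$, of large residue characteristic and split completely in $F''$. For $\tau\in\cT_n$ let $\Sigma$ be the unitary cuspidal representation attached to $M\otimes r(\tau)$. Local-global compatibility, applied for two different primes $\ell$, gives
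\[
L^S(s,\Pi\times\tau)=L^S(s,\pi\times\Sigma).
\]
This is entire because $4m>b$.

Finite local $\gamma$-factors depend only on semisimplified parameters. So the factors above $S_0$ are independent of $\tau$ and $n$, and the same holds above $S_\infty$. Let $\gamma(s)$ be their product; it has the properties required in Theorem~\ref{converse}. Above $\fq$ the product of the factors is
\[
\prod_\mu\prod_{i=1}^m\epsilon(s,\mu\chi_i)\,\epsilon(s,\mu\chi_i^{-1})
=R^{2mN(1/2-s)}\prod_\mu\mu(\varpi_\fq)^{4nm}\prod_{i=1}^m\chi_i(-1)^N,
\]
where $\mu$ runs over $N$ fixed unramified unitary characters. As $N$ is even, \eqref{FE} holds. By Theorem~\ref{converse}, $\Pi$ is automorphic. If $F''=k$ we are done.

Otherwise, base change shows that $Z+Z^c$ is a sum of allowed representations, where $c$ is complex conjugation. It remains to separate the two terms. Fix a complex embedding of $F''$. For suitable $e>0$ there is an everywhere unramified Hecke character $\chi$ with $\chi((x))=(x/|x|)^e$. Put $\nu=\chi^c/\chi$. If $w\ne w^c$ and $w^h=(x)$, then $\nu(w)^h=(\bar x/x)^e$ is not a root of unity.

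Apply what we have proved to $\pi\chi^j$ and twist by $\chi^{-j}$. For each $j\geq0$ we obtain a sum $X_j$ of allowed representations, of total rank $4b$, with local parameters $Z+\nu^jZ^c$. By strong multiplicity one,
\[
X_j=X_0+(1+\nu+\dots+\nu^{j-1})(X_1-X_0).
\]
Since the ranks are bounded, the coefficients of $X_1-X_0$ sum to zero on every orbit of twisting by $\nu$. Hence $X_1-X_0=(\nu-1)X'$, for a combination $X'$ of allowed representations of rank at most $4b$. For $w\ne w^c$ the element $[\nu(w)]-1$ is not a zero divisor in $\Z[\C^\times]$. So $Z_w=(X_0-X')_w$ for almost all such $w$, and these include almost all places of degree one. \qed

\section{The converse theorem}
We now prove Theorem~\ref{converse}. The Whittaker functions of $\Pi$ define a series $\Theta$ on the affine group of $k^N$. We show that \eqref{FE} makes $\Theta$ small away from the zero section. This forces its Fourier coefficients to extend continuously, and the extension is an automorphic function.

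\subsection{Notation}
Put $\varepsilon=1/(100N^3)$ and $m=1000N^4$. Choose $D$ so far from the walls that its $K$-finite matrix coefficients are $O(\|g\|^{-\alpha})$, with $\alpha$ sufficiently large in terms of $N$; this is possible by \cite{Mi}. The letter $C$ denotes exponents that depend only on $N$, and not on $\alpha$ or $k$. Implied constants may depend on all the fixed data. A quantity is \emph{negligible} if it is $O(R^{C-\alpha})$.

Write $\A=\A_k$, let $\psi$ be the standard character of $k\backslash\A$, and put $[H]=H(k)\backslash H(\A)$. For an adelic vector or matrix, $\|\cdot\|$ is the product of the local norms. These are maximum norms at finite places, and Euclidean or operator norms at real places. Nonzero rational vectors have norm at least $1$.

Realize $G$ using the antidiagonal form. Let $B=TU$ be its upper triangular Borel subgroup, and put $\psi(u)=\psi(\sum_{i\le m}u_{i,i+1})$. Let $E_i$ be the span of the first $i$ basis vectors. We have $\GL_N\subset P\subset\GL_{N+1}\subset G$, where
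\[
P=\Big\{(a,x)=\begin{pmatrix}a&x\\0&1\end{pmatrix}:a\in\GL_N\Big\}.
\]
Put $U_P=U\cap P$ and $U_N=U\cap\GL_N$. Let $Q$ be the stabilizer of $E_{N+1},\dots,E_m$, with unipotent radical $Y$. The group $P$ normalizes $Y$ and fixes $\psi|_Y$.

Let $W^S=\prod_{v\notin S}W_v$ be the normalized spherical Whittaker function of $\Pi$. Let $\mathcal A$ be the set of diagonal $a\in\GL_N(\A^S)$ with $a_v=\varpi_v^{\lambda_v}$, where each $\lambda_v$ is a partition. For $a\in\mathcal A$ put $\nn(a)=|\det a|^{-1}$.

\subsection{Poincar\'e series}
Choose $h_1,\dots,h_m\in\cO_\fq$ with $0,\pm h_1,\dots,\pm h_m$ distinct modulo $\fq$. On the principal congruence subgroup $K(n)\subset G(\cO_\fq)$ of level $\fq^n$, define the character
\[
\theta_n(\kappa)=\psi\Big(\varpi_\fq^{-2n}\sum_{i\le m}\big(h_i(\kappa_{ii}-1)+\kappa_{i,i+1}\big)\Big).
\]
Let $t\in T(k_\fq)$ have first $m$ entries $t_i=\varpi_\fq^{-2n(m+1-i)}$, so that $|t_i|=R^{m+1-i}$. Then $\theta_n(t^{-1}ut)=\psi(u)$ for $u\in U\cap tK(n)t^{-1}$.

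Define $\ff=\prod\ff_v$ on $G(\A)$ as follows. For $v\notin S$ take the characteristic function of $G(\cO_v)$, and at $\fq$ take $\theta_n$ extended by zero. For $v\in S_\infty\cup S_0$ take a fixed $K$-finite matrix coefficient of $D$ or $\sigma_v$ with $\int_{U(k_v)}\ff_v\bar\psi\ne0$. This exists because these representations are generic and square-integrable (\cite[\S6.3]{SV}, \cite[Ch.~15]{Wa}). For $a\in\mathcal A$ put
\[
f_a(x)=\kappa_a\int_{U(\A)}\ff((at)^{-1}ux)\bar\psi(u)\,du,\qquad \varphi_a(x)=\sum_{\gamma\in U(k)\backslash G(k)}f_a(\gamma x).
\]
The constant $\kappa_a\ll(\nn(a)R)^C$ is chosen so that, at each $v\notin S_\infty\cup S_0$, the local factor of $f_a$ equals $1$ at $(at)_v$.

We may write $\varphi_a(x)$ as an integral over $u\in[U]$ of a sum over $\gamma\in G(k)$ of terms $\kappa_a\ff(h)\bar\psi(u)$, where
\[
h=(at)^{-1}u\gamma x,\qquad \ff(h)\ll\|h\|^{-\alpha}.
\]
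Take $u$ in a fixed compact set. If $\gamma,\gamma'$ both give $\|h\|\le H$, then $\|\gamma'\gamma^{-1}\|\ll\|at\|^2H^2$. By Schanuel's theorem the number of elements of $G(k)$ of norm at most $H$ is $O(H^{(2m+1)^2})$. Hence, uniformly in $x$ and $H\geq1$,
\begin{equation}\label{count}
\text{the terms with $\|h\|\ge H$ contribute $\ll(\nn(a)R)^CH^{C-\alpha}$ in absolute value.}
\end{equation}

The series $\varphi_a$ is cuspidal. More precisely, let $U'$ be the unipotent radical of a proper standard parabolic. Then any subseries over a right $U'(k)$-invariant set of $\gamma$ has zero constant term along $U'$. Indeed, after unfolding, each term either vanishes because of $\psi$ or has a local factor
\[
\int_{(U'\cap\gamma^{-1}U\gamma)\backslash U'}f_{a,v}(\gamma u'x)\,du'\qquad(v\in S_0).
\]
Whittaker functions of $\sigma_v$ have compact support modulo $U$, and unipotent orbits in $U\backslash G$ are closed. So this integral defines a $U'$-invariant functional on $\sigma_v$, which must vanish.

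\begin{lem}\label{spectral}
The cusp form $\varphi_1$ is a finite sum $\sum\varphi^\tau$ with $\varphi^\tau\in\tau\in\cT_n$. For $\Re s$ large,
\[
L^S(2s,\Pi,\wedge^2)\sum_{a\in\mathcal A}W^S(a)\,\nn(a)^{-s-m+N/2}\,\varphi_a=\sum_\tau L^S(s,\Pi\times\tau)\,\varphi^\tau .
\]
\end{lem}
\begin{proof}
Unfolding gives $\langle\varphi_a,\varphi\rangle=\int_{U(\A)\backslash G(\A)}f_a\overline{W_\varphi}$ for every cusp form $\varphi$. So the representations $\tau$ that occur are globally generic. They have the required components away from $\fq$, and $\tau_\fq$ contains $\theta_n$.

The linear form defining $\theta_n$ corresponds to a triangular element of the Lie algebra that is regular semisimple modulo $\fq$. It is $G(\cO_\fq)$-conjugate to its diagonal part. Thus $\tau_\fq$ contains a character of $T(\cO_\fq)K(n)$ that is trivial on the root subgroups and whose composite with every coroot has conductor $\fq^{2n}$. By \cite[Theorem~7.7]{Ro} this is a type for the corresponding principal series. So $\tau\in\cT_n$.

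By the Casselman--Shalika formula, the $\tau$-component of $\varphi_a$ is $\delta_B(a)^{-1/2}\prod_v\mathrm{sp}_{\lambda_v}(\tau_v)\,\varphi^\tau$, where $\mathrm{sp}_\lambda$ is the irreducible character of $\mathrm{Sp}_{2m}(\C)$. Likewise $W^S(a)=\delta_B(a)^{1/2}\nn(a)^{m-N/2}\prod_vs_{\lambda_v}(\Pi_v)$, where $s_\lambda$ is the Schur polynomial. Now apply Littlewood's identity, valid for $N\le m$:
\[
\sum_\lambda s_\lambda(x)\,\mathrm{sp}_\lambda(y)=\prod_{i<j}(1-x_ix_j)\prod_{i,j}(1-x_iy_j)^{-1}(1-x_iy_j^{-1})^{-1}.\qedhere
\]
\end{proof}

For $p\in P(\A)$ put
\[
I_a(p)=\int_{[Y]}\varphi_a(ypt)\bar\psi(y)\,dy,\qquad J_a(p)=\sum_{\gamma\in U_P(k)\backslash P(k)}f_a(\gamma pt).
\]
Write $X=|\det p|^{-1}$. Given a large $X$, we always choose $n$ so that
\[
R^{mN+N+2}\le X\ll R^{mN+N+2}.
\]

\begin{lem}\label{geometric}
\textup{(a)} With absolute values on its terms, $J_a(p)$ is
\[
\ll(\nn(a)R)^C\max\big(X/\nn(a),\,\nn(a)/X\big)^{(C-\alpha)/(N+1)}.
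\]
\textup{(b)} Suppose that $\|\eta p\|\ge R^{2N+2-m}$ for all nonzero row vectors $\eta\in k^{N+1}$, and that $\nn(a)\le XR^{N+2}$. Then $I_a(p)-J_a(p)$ is negligible.
\end{lem}
\begin{proof}
Let $x=ypt$. For a rational subspace $E$ with Pl\"ucker vector $\omega$, put $H(E)=\|x^{-1}\omega\|$. For $N+1\le i\le m$, and $h$ as above,
\begin{equation}\label{heights}
H(E_i)=X\,|t_1\cdots t_i|^{-1},\qquad \|h\|^{-i}\le\frac{H(\gamma^{-1}E_i)}{\nn(a)\,|t_1\cdots t_i|^{-1}}\le\|h\|^i.
\end{equation}
If $\gamma\in P(k)$, then $\gamma^{-1}E_{N+1}=E_{N+1}$. So (a) follows from \eqref{count}.

A Bruhat cell $BwB$ contributes to the Whittaker coefficient of a Poincar\'e series only if $w$ is \emph{relevant}, that is, $w=w_0w_M$ with $w_M$ the long element of a standard Levi subgroup. For a relevant $w\ne1$ there is $j$, with $1\le j\le m$, such that $w$ exchanges $E_j$ with the span of the last $j$ basis vectors and fixes the other coordinate lines. Let $\Omega$ be the union of the sets $B(k)wQ(k)$ over these $w$.

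Consider the part of $I_a$ coming from $\gamma\notin\Omega$. It is a function on $[P]$. Its constant term along the radical of type $(i,N+1-i)$ contains, as an inner integral, the constant term along the radical of the stabilizer of $E_i$ in $G$. So it is cuspidal. Its Whittaker coefficient comes from the cell $w=1$ alone, and equals $f_a(pt)$ because $G$ is adjoint. By the Piatetski-Shapiro--Shalika expansion on $P$, this part is $J_a(p)$.

It remains to show that $\|h\|\gg R$ for $\gamma\in\Omega$. Put $i=\max(j,N+1)$, $E'=\gamma^{-1}E_i$ and $E''=E_i\cap E'$. Since $Q$ preserves $E_i$, the quotients $E_i/E''$ and $E'/E''$ have dimension $j$, and the form pairs them perfectly. This pairing has norm at most $1$ at each place. The product formula for its determinant gives
\begin{equation}\label{product}
H(E'')^2\le H(E_i)H(E').
\end{equation}

If $j>N$, then $H(E'')=1$ and $|t_1\cdots t_i|\ge R^{(N+1)(m-N)}$. So \eqref{heights} and \eqref{product} give $1\ll\|h\|^mR^{-2m+2N^2+5N+6}$, and $\|h\|\gg R$.

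If $j\le N$, then $H(E'')/H(E_{N+1})$ is the height of the annihilator of $E''$ in the row space $k^{N+1}$, for the norm $\|\eta pt\|$. This annihilator is nonzero, and $\|\eta pt\|\ge R^{m-N}\|\eta p\|\ge R^{N+2}$ for $\eta\neq0$. By Minkowski's theorem its height is $\gg R^{N+2}$. Hence
\[
R^{2N+4}\ll H(E')/H(E_{N+1})\le\|h\|^{N+1}R^{N+2},
\]
and again $\|h\|\gg R$.
\end{proof}

\subsection{The series $\Theta$}
Define $\mathcal F=\prod\mathcal F_v$ on $P(\A)$, with $\mathcal F(up)=\psi(u)\mathcal F(p)$ for $u\in U_P(\A)$, as follows.
\begin{itemize}
\item For $v\in S_\infty\cup S_0$, it is the restriction of $f_{1,v}$.
\item At $\fq$ it is supported on $U_P\GL_N(\cO_\fq)$ and equals $1$ on $\GL_N(\cO_\fq)$.
\item For $v\notin S$, $\mathcal F_v(a,x)=\psi(x_N)W_v(a)$ if the last row of $a$ is integral, and $0$ otherwise.
\end{itemize}
Put $\Theta(p)=\sum_{\gamma\in U_P(k)\backslash P(k)}\mathcal F(\gamma p)$. This does not depend on $n$. Call $p$ \emph{generic} if $\|\eta p\|\ge X^{\varepsilon-1/N}$ for all nonzero $\eta\in k^{N+1}$.

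\begin{prop}\label{generic}
For large $X$, the series $\Theta(p)$ converges absolutely and locally uniformly, and is $O(X^C)$. If $p$ is generic, then $\Theta(p)\ll X^{-2}$.
\end{prop}
\begin{proof}
First consider $\Theta_n=\sum_aW^S(a)J_a$. This is the series $\Theta$ with $\mathcal F_\fq$ replaced by $\mathcal F_{\fq,n}(p)=f_{1,\fq}(pt)$. Lemma~\ref{geometric}(a) gives its convergence and the bound $O(X^C)$. We show that it is negligible if $p$ satisfies the hypothesis of Lemma~\ref{geometric}(b).

Define $b_j$ by
\[
\sum_{j\ge1}b_jj^{-s}=L^S(2s,\Pi,\wedge^2)\sum_aW^S(a)I_a(p)\,\nn(a)^{-s-m+N/2},
\]
and define $\tilde b_j$ in the same way from $\tilde\Pi$. Both are $O((jR)^C)$ by \eqref{count}. By Lemma~\ref{geometric}, both are negligible for $j\le X_0:=XR^{-N-1}$. By Lemma~\ref{spectral}, the two series are entire and related by \eqref{FE}. So for a fixed smooth $\phi$ supported in $[1/2,2]$, Mellin inversion gives
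\[
\sum_jb_j\,\phi(j/Z)=c_nR^{mN}\sum_j\frac{\tilde b_j}{j}\,\phi^*(jZR^{-2mN}).
\]
Here $\phi^*$ is independent of $n$, and $\phi^*(y)\ll_\beta y^{-\beta}$ for every $\beta\ge1$.

This sum is negligible for every $Z>0$. If $Z\le X_0/2$, use the left side. Otherwise use the right side, with $\beta=1$ for $j\le X_0$. For $j>X_0$ we have $jZR^{-2mN}\ge(j/X_0)R^2/2$, and we take $\beta$ large.

Dividing by the Dirichlet series $L^S(2s,\Pi,\wedge^2)$ and absorbing a power of $y$ into $\phi$, we find that $\sum_aW^S(a)I_a(p)\phi(\nn(a)/Z)$ is negligible for $Z\le2XR^{N+1}$. By Lemma~\ref{geometric}(b) we may replace $I_a$ by $J_a$. Sum over a dyadic partition of unity. The terms with $\nn(a)>XR^{N+1}$ are negligible in total by Lemma~\ref{geometric}(a). So $\Theta_n(p)$ is negligible.

We pass from $\mathcal F_{\fq,n}$ to $\mathcal F_\fq$ by means of Howe vectors. Put $L=2n(N+1)$. The function $\mathcal F_{\fq,n}$ is right invariant under the elements of $P(\cO_\fq)$ that are $1$ modulo $\fq^L$, and $\mathcal F_{\fq,n}(1)=1$. Let $\mathcal J$ be the group of $\kappa\in P(k_\fq)$ with $\kappa_{ij}-\delta_{ij}\in\fq^{L+2L(i-j)}$. Project $\mathcal F_{\fq,n}$ on the right to the character $\psi(\sum\kappa_{i,i+1})$ of $\mathcal J$. By the Iwahori factorization, this amounts to averaging over $\mathcal J\cap U_P$, so the value at $1$ is still $1$.

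The resulting function is supported on $U_P\mathcal J$. Indeed, at a point $(a,0)$ of its support, equivariance under the last column of $\mathcal J$ forces the last row of $a$ to be the last row of an element of $\mathcal J\cap\GL_N$. Divide by that element and use induction on $N$. Averaging further over $\GL_N(\cO_\fq)$ gives $\mathcal F_\fq$ times a volume of size at least $R^{-C}$.

So $\Theta(p)$ is a combination, of total weight $O(R^C)$, of values $\Theta_n(pp')$ with $|\det p'|=1$ and $\|p'^{-1}\|\le R^{2N(N+1)}$. If $p$ is generic, then $\|\eta pp'\|\gg R^{8N^2-2N-2-m}$, so Lemma~\ref{geometric}(b) applies to $pp'$. For $\alpha$ large, a negligible quantity is $O(X^{-2})$.
\end{proof}

Next we use the Hecke relations to enlarge the region where $\Theta$ is small. Put $\delta=5N^2\varepsilon=1/(20N)$ and $\langle a\rangle=\|a\|\|a^{-1}\|$, which is unchanged by scalars. If $|\det a|=X^{-1}$ and $\langle a\rangle\le X^\varepsilon$, then nonzero rational rows $\xi$ and columns $x'$ satisfy
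\begin{equation}\label{balanced}
\|\xi a\|\ge X^{-1/N-\varepsilon},\qquad\|a^{-1}x'\|\ge X^{1/N-\varepsilon}.
\end{equation}

\begin{prop}\label{major}
Let $X=|\det a|^{-1}$ be large, let $\langle a\rangle\le X^\varepsilon$, and let $z\in\A^N$. Then $\Theta(a,az)\ll X^{-1}$, unless $z$ is congruent modulo $a^{-1}k^N$ to a vector $z_0$ that is integral outside $S$ and has $\|(1,z_0)\|\le X^\delta$.
\end{prop}
\begin{proof}
Put $p=(a,az)$. We shall use the following identity, for $v\notin S$ and an integral matrix $b\in\GL_N(k_v)$:
\begin{equation}\label{hecke}
\int_{\cO_v^N}\mathcal F_v\big(\,\cdot\,(b,y)\big)\,dy\quad\text{is $\mathcal F_v$ with $W_v$ replaced by $W_v(\,\cdot\,b)$.}
\end{equation}
It holds because the integral over $y$ restores the condition that the last row be integral.

Call a nonzero $\eta=(\xi,\xi_0)\in k^N\times k$ \emph{short} if $\|\eta p\|<X^{-1/N+5N\varepsilon}$. A short vector has $\xi\ne0$.

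\emph{Case 1: the parts $\xi$ of the short vectors lie in a hyperplane.} Fix once and for all a place $\fl\notin S$. Multiplying $p$ on the right by an element of $\GL_N(\cO_\fl)$, we may assume that the last coordinate of $(\xi a)_\fl$ vanishes on this hyperplane. Let $b_{u,e}$ be the identity matrix with its last row replaced by $(u,\varpi_\fl^e)$, where $u\in\cO_\fl^{N-1}$.

The operator $\mathcal U=\sum_{u\bmod\fl}b_{u,1}$ satisfies $\mathcal U^e=\sum_{u\bmod\fl^e}b_{u,e}$. It acts on the $N$-dimensional space of parahoric invariants containing $W_\fl$, and its eigenvalues there are $q_\fl^{(N-1)/2}$ times the Satake parameters. These have absolute value greater than $1$. So for every $e\geq0$ we can write $W_\fl=\sum_{i<N}d_i\,\mathcal U^{e+i}W_\fl$, with the $d_i$ bounded independently of $e$.

Choose $q_\fl^e\asymp X^{3N\varepsilon}$. By \eqref{hecke}, $\Theta(p)$ is a combination, of total weight $O(X^{3N^2\varepsilon})$, of values $\Theta(p')$ with $p'=p\,(b_{u,e+i},y)$. For short $\eta$ we have $\|\eta p'\|=\|\eta p\|\ge X^{-1/N-\varepsilon}$ by \eqref{balanced}. For the other $\eta\neq0$ we have $\|\eta p'\|\gg X^{-1/N+2N\varepsilon}$. Since $|\det p'|^{-1}\asymp X^{1+3N\varepsilon}$, every $p'$ is generic. Proposition~\ref{generic} gives $\Theta(p)\ll X^{-1}$.

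\emph{Case 2: there are $N$ short vectors $\eta_i$ whose parts $\xi_i$ are independent.} Translating $z$ by $a^{-1}k^N$, we may assume $\eta_i=(\xi_i,0)$. Then
\[
X^{-1}\|(1,z)\|=\|\eta_1p\wedge\dots\wedge\eta_Np\|\le X^{-1+\delta}.
\]
The two cases prove the proposition without the condition of integrality.

Finally, suppose that $\|(1,z)\|\le X^\delta$ and that $z_v$ is not integral for some $v\notin S$. Then $q_v\le X^\delta$, so we may choose $e$ with $X^{2\delta}<q_v^e\le X^{3\delta}$. Apply \eqref{hecke} to the scalar $b=\varpi_v^e$. Up to a constant of absolute value $1$, it expresses $\Theta(p)$ as an average of values $\Theta(a',a'z')$, where $a'=a\varpi_v^e$ and $z'=\varpi_v^{-e}(z+y)$.

Here $X\le X':=|\det a'|^{-1}\le X^2$ and $X^{2\delta}<\|(1,z')\|\le X^{4\delta}$. Suppose that a translate $z''=z'+a'^{-1}x'$ had $\|(1,z'')\|\le X'^\delta$. Then $x'\ne0$ and $\|a'^{-1}x'\|\ll X^{6\delta}$, contrary to \eqref{balanced}. So by what we have already proved, all these values are $O(X^{-1})$.
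\end{proof}

\subsection{Construction of an automorphic function}
Let $W=\mathcal F_S\,W^S$ on $\GL_N(\A)$, so that $W(1)\ne0$. Write $e_N=(0,\dots,0,1)$. For a row vector $\xi\in k^N$ put
\[
\mathcal W_\xi(g)=\sum_{\gamma\in U_N(k)\backslash\GL_N(k),\ e_N\gamma=\xi}W(\gamma g),
\]
which is $0$ for $\xi=0$. Then $\Theta(a,x)=\sum_\xi\mathcal W_\xi(a)\psi(\xi x)$, summed over those $\xi$ with $\xi a$ integral outside $S$. Each $\mathcal W_\xi$ is a Hecke eigenfunction outside $S$ with the eigenvalues of $\Pi$. Also $\mathcal W_\xi(\gamma g)=\mathcal W_{\xi\gamma}(g)$ for $\gamma\in\GL_N(k)$.

Fix $g\in\GL_N(\A)$. For $r\in\Z$ put $a_r=g\varpi_\fl^r$ and $X_r=|\det a_r|^{-1}$. The vectors $(\xi g)_S$, with $\xi a_r$ integral outside $S$, form a lattice $\Lambda_r\subset k_S^N$. These lattices increase with $r$ and have dense union. For self-dual measures, the dual lattice $\Lambda_r^*$ has covolume $X_r$. Define a function on $k_S^N/\Lambda_r^*$ by
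\[
\mu_r(z)=X_r^{-1}\sum_{(\xi g)_S\in\Lambda_r}\mathcal W_\xi(g)\,\psi(\xi gz).
\]
Up to a value of the central character of $\Pi_\fl$, this is $X_r^{-1}\Theta(a_r,a_rz)$. Comparing Fourier coefficients shows that $\mu_r$ is the periodization of $\mu_{r+1}$ over $\Lambda_r^*/\Lambda_{r+1}^*$.

Let $\cB_r=\{z\in k_S^N:\|(1,z)\|\le X_r^\delta\}$, and suppose that $X_r$ is large and at least $\langle g\rangle^{1/\varepsilon}$. By \eqref{balanced}, $\cB_{r+1}$ injects into $k_S^N/\Lambda_r^*$. By Proposition~\ref{major}, the integral of $|\mu_r|$ outside the image of $\cB_r$ is $O(X_r^{-1})$. Periodization does not increase $L^1$-norms, and it preserves the norm of a function supported in $\cB_{r+1}$. Therefore
\[
\|\mu_{r+1}1_{\cB_{r+1}}-\mu_r1_{\cB_r}\|_{L^1(k_S^N)}\ll X_r^{-1}.
\]
So $\mu_r1_{\cB_r}$ converges in $L^1$. Let $\Psi_g$ be the Fourier transform of the limit. It is continuous on $k_S^N$, and Fourier inversion on $k_S^N/\Lambda_r^*$ gives
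\[
\Psi_g((\xi g)_S)=\mathcal W_\xi(g)\qquad\text{whenever }(\xi g)_S\in\textstyle\bigcup_r\Lambda_r .
\]

Put $\Phi(g)=\Psi_g(e_N)$. The convergence is locally uniform in $g$, so $\Phi$ is continuous. The bound $\Theta\ll X^C$ at the first admissible $r$ gives $\Phi(g)\ll\langle g\rangle^{C/\varepsilon}$. The displayed identity shows that $\Phi$ is left invariant under $\GL_N(k)$ and spherical outside $S$.

The function $\Phi$ has the Hecke eigenvalues of $\Pi$. Indeed, a Hecke relation involves finitely many translates $gh_i$ with $h_i\in\GL_N(\A^S)$. By strong approximation, the $\xi$ for which $\xi g$ and all the $\xi gh_i$ are integral outside $S\cup\{\fl\}$ are dense in $k_S^N$. So the relation passes from the $\mathcal W_\xi$ to $\Phi$.

Finally, $\Phi=\mathcal W_{e_N}$ on $U_N(\A)$. So the Whittaker coefficient of $\Phi$ at $1$ is $W(1)$, and $\Phi\ne0$. The next lemma completes the proof of Theorem~\ref{converse}.

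\begin{lem}
Let $\Phi\ne0$ be a continuous function of moderate growth on $[\GL_N]$ that is a spherical Hecke eigenfunction outside $S$. Then its eigenvalues are those of an isobaric automorphic representation unramified outside $S$.
\end{lem}
\begin{proof}
After convolving at $S$, we may assume that $\Phi$ is smooth and of uniform moderate growth. Choose a standard parabolic, with Levi subgroup $\mathbf M=\prod_{i=1}^b\GL_{N_i}$, that is minimal among those along which $\Phi$ has a nonzero constant term. After a right translation at $S$, this constant term restricts to a nonzero cuspidal function on $[\mathbf M]$. Pair it over $\mathbf M(k)\backslash\mathbf M(\A)^1$ with a suitable vector in a cuspidal representation $\bigotimes\pi_i$ unramified outside $S$. This gives a nonzero continuous function $\phi$ on the split center $\R^b$.

Let $T_{i,v}$ be translation by $\log q_v$ in the $i$th variable. Form the $N$ commuting operators $\beta T_{i,v}$, where $\beta$ runs over the Satake parameters of $\pi_{i,v}$, with the usual modulus shift. The Hecke relations say that their symmetric functions act on $\phi$ by the symmetric functions of the Satake parameter of $\Phi$. In particular, a nonzero polynomial in each $T_{i,v}$ kills $\phi$.

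Use two places $v,v'$ of different residue characteristics. A nonzero polynomial in $q_v^s$ and one in $q_{v'}^s$ have only finitely many common zeros. By spectral synthesis on $\R$ \cite{Sc}, in each variable $\phi$ lies in a fixed finite-dimensional space of exponential polynomials. So the translates of $\phi$ span a finite-dimensional space, which contains a character of $\R^b$. This character satisfies all the Hecke relations. Thus, for suitable $s_i\in\C$, the isobaric sum of the $\pi_i|\cdot|^{s_i}$ has the required eigenvalues at every $v\notin S$.
\end{proof}

\end{document}
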